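\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
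\newcommand{\cG}{\mathcal G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\ws}{\mathrm{ws}}

\begin{document}
\title[Isogeny orbits and subvarieties of any dimension]{Unlikely Intersections between Isogeny Orbits and Subvarieties of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_0$ be a complex abelian variety of dimension $g$ and let $\Gamma\subset A_0$ be a subgroup of finite rank. In the universal abelian variety, consider the isogenous images of the sets $\Gamma+B_0$, where $B_0$ runs over the abelian subvarieties of codimension at least $k$. We prove that an irreducible subvariety in which these points are Zariski dense has codimension at most $g-k$ in a weakly special subvariety. The bound is optimal. This extends a theorem of Dill from curves over the algebraic numbers to all complex subvarieties, and it proves the Zilber--Pink conjecture for the points above an isogeny class. The proof combines diophantine approximation in the fibers with a $p$-adic argument across the fibers.
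\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi:\cA\to S$ be an abelian scheme of relative dimension $g$ over a smooth irreducible variety. Varieties are complex unless we name another field, and subvarieties are closed. Let $A_0$ be an abelian variety of dimension $g$ and $\Gamma\subset A_0$ a subgroup of finite rank. Following Dill \cite{Dill}, we consider for $0\le k\le g$ the enlarged isogeny orbit
\[\cA^{[k]}_\Gamma=\bigcup\phi(\Gamma+B_0).\]
The union runs over all $s\in S$, all isogenies $\phi:A_0\to\cA_s$ and all abelian subvarieties $B_0\subset A_0$ of codimension at least $k$.

Let $\mathfrak A_g\to A_g$ be the universal principally polarized abelian variety with a sufficiently fine level structure. If $V\subset\mathfrak A_g$ is irreducible, then $\langle V\rangle$ and $V^{\ws}$ denote the smallest special and the smallest weakly special subvariety containing $V$. The expected behavior of enlarged isogeny orbits is dictated by Pink's form \cite{Pink} of the Zilber--Pink conjecture.

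\begin{conj}\label{conj}
The points $u\in V$ with $\dim\langle u\rangle<\dim\langle V\rangle-\dim V$ are not Zariski dense in $V$.
\end{conj}

Dill \cite[Theorem 1.2]{Dill} determined which curves over $\Qb$ that dominate the base of a non-isotrivial abelian scheme can meet $\cA_\Gamma^{[k]}$ in infinitely many points. In higher dimension, two extreme cases have been settled since. The first is $k=g$, the Andr\'e--Pink--Zannier conjecture. After partial results of Gao \cite{Gao17} and Dill \cite{Dill2}, Richard and Yafaev proved it for $A_g$ \cite{RY} and treated further mixed cases \cite{RY2}, and Richard \cite{Richard} proved it for $\mathfrak A_g$ over $\Qb$. The second is that of a subvariety of a single fiber. Here Habegger and Pila \cite{HP} dealt with curves and with non-degenerate subvarieties, and the general statement over $\Qb$ is proved in a preprint of OpenAI \cite{OAI}.

We treat every $k$, every base and every subvariety.

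\begin{thm}\label{thm:main}
Let $V\subset\mathfrak A_g$ be an irreducible subvariety. If $V\cap(\mathfrak A_g)^{[k]}_\Gamma$ is Zariski dense in $V$, then
\[\dim V^{\ws}-\dim V\le g-k.\]
\end{thm}

Equality occurs for every $k$. Indeed, take a general subvariety of relative dimension $k$ in the $g$-th fibered power of a universal elliptic curve, and consider the points above an isogeny class whose first $k$ coordinates are torsion.

For an arbitrary abelian scheme, let $\operatorname{var}(\cA)$ be the dimension of the image of $S$ in a moduli space of polarized abelian varieties. We call a point of the geometric generic fiber \emph{constant} if it comes from a complex point of the trace.

\begin{thm}\label{thm:scheme}
Let $\mathcal V\subset\cA$ be an irreducible subvariety that dominates $S$. If $\mathcal V\cap\cA^{[k]}_\Gamma$ is Zariski dense in $\mathcal V$, then $\mathcal V$ lies in an irreducible subvariety $\mathcal W\subset\cA$ of codimension at least
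\[k-(\dim\mathcal V-\operatorname{var}(\cA))\]
such that each component of the geometric generic fiber of $\mathcal W$ is a translate of an abelian subvariety by the sum of a torsion point and a constant point.
\end{thm}

Dill's theorem is the case $\dim\mathcal V=\operatorname{var}(\cA)=1$, with all data defined over $\Qb$. Theorem \ref{thm:main} also settles the part of Conjecture \ref{conj} that concerns one isogeny class.

\begin{cor}\label{cor}
Let $V\subset\mathfrak A_g$ be irreducible. The points $u\in V$ that lie in a fiber isogenous to $A_0$ and satisfy $\dim\langle u\rangle<\dim\langle V\rangle-\dim V$ are not Zariski dense in $V$.
\end{cor}

These results are not effective, and they say nothing about points in infinitely many isogeny classes.

The proof in \cite{Dill} bounds the height of an intersection point polynomially in its degree and then counts rational points. In higher dimension, even the condition $Nz(s)\in Y_s$, for a section $z$ and a family of curves $Y_s$, provides no known bound for the integer $N$. We therefore argue differently. Let $x\in\cA_s$ be an intersection point, and let $D$ be the degree of $s$ over a fixed number field $K$.

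In Sections \ref{sec:height} and \ref{sec:galois}, we reduce to the case where $x$ has degree $D^{o(1)}$ over $K(s)$. Section \ref{sec:height} has the same architecture as \cite{OAI}: one separates height scales, repeats the slower coordinates, compares two measures as Ullmo \cite{Ullmo} and Zhang \cite{Zhang} did, and applies the product theorem as in the method of Vojta and Faltings. Barroero, Dill and K\"uhne \cite{BDK} use a related argument for products of two curves. Since our abelian variety varies, the compactness arguments in these works are not available. We replace them by an estimate for conormal vectors and by the arithmetic Hodge index theorem. The theorem of \cite{OAI} itself is not used.

The degree bound lets us choose a prime $p=D^{o(1)}$ at which $x$ is only mildly ramified. The $p$-adic logarithm turns the subgroup condition into a linear one, whatever the degree of the subgroup. In Sections \ref{sec:frob} and \ref{sec:trans}, we use the crystalline Frobenius to prove an inequality of Schanuel type for the Galois conjugates of $(s,x)$. The use of a Frobenius difference equation is inspired by Buium \cite{Buium}, Hrushovski \cite{Hru} and Scanlon \cite{Scanlon}, and its linearization by Pillay and Ziegler \cite{PZ}. For a fixed abelian variety, see also Dogra and Saha \cite{DS}. Section \ref{sec:proof} contains the proofs of the results stated above.

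\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Weakly special subvarieties}
We write points of an abelian scheme as $u=(s,x)$ with $x\in\cA_s$, and $B(x)$ for the smallest algebraic subgroup containing $x$. The $1$-motive $[\Z\to\cA_s]$, $1\mapsto x$, defines a variation of mixed Hodge structures $\cE$ on $\cA$. It is an extension of the trivial variation by the first homology $\cH$ of the fibers.

Let $W\subset\cA$ be irreducible. We denote by $G(W)$ and $G(\pi W)$ the connected algebraic monodromy groups of $\cE$ on $W$ and of $\cH$ on $\pi W$. Let $A(W)$ be the smallest abelian subvariety of the geometric generic fiber over $\pi W$ modulo which the generic point of $W$ is the sum of a torsion point and a constant point. In a universal family, the results of Andr\'e \cite{Andre} and Gao \cite[Proposition 1.1]{Gao17} give
\begin{equation}\label{eq:ws}
\begin{gathered}
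\dim W^{\ws}=\dim(\pi W)^{\ws}+\dim A(W),\qquad \dim\langle u\rangle=\dim\langle s\rangle+\dim B(x),\\
\dim G(W)=\dim G(\pi W)+2\dim A(W).
\end{gathered}
\end{equation}
Moreover, $G(\pi W)$ is a normal subgroup of the derived generic Mumford--Tate group of $\pi W$ \cite[Theorem 1]{Andre}. We put $\delta(W)=\dim W^{\ws}-\dim W$.

A special subvariety of a moduli space of polarized abelian varieties has a finite cover $\cS=\prod_{j\in J}\cS_j$ by a product of connected Shimura varieties with $\Q$-simple adjoint groups. Let $\cA\to\cS$ be the induced family, and let $G_j$ be the almost simple factors of its monodromy group. We take the level neat and such that the $3$-torsion is constant. Homomorphisms between fibers are then defined over the fields of the base points \cite{Silverberg}. For $I\subset J$, let $\cA_I$ be the largest abelian subscheme on whose homology all $G_j$ with $j\notin I$ act trivially. It descends to $\cS_I=\prod_{j\in I}\cS_j$.

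\begin{defn}
The family $\cA\to\cS$ is \emph{split} if none of the $\cA_{\{j\}}$ is isotrivial. A \emph{projection} is a map $(s,x)\mapsto(s_I,\epsilon x)$, where $\epsilon:\cA\to\cA_I$ is a homomorphism.
\end{defn}

The families $\cA_I\to\cS_I$ and products of split families are split. If $\pi W$ is Hodge generic in $\cS$, then $G(\pi W)$ is the product of those $G_j$ for which $s_j$ is not constant on $W$.

\begin{lem}\label{lem:split}
Every family $\cA'\to\cS$ as above is a direct factor of a split family $\cA\to\cS$ with the following property: if $\cA'_s$ runs through one isogeny class, then $\cA_s$ runs through finitely many.
\end{lem}

\begin{proof}
Fix a special point $o\in\cS$. Let $s^{(j)}$ be obtained from $o$ by replacing $o_j$ with $s_j$, and put $\cA_s=\cA'_s\times\prod_j\cA'_{s^{(j)}}$. The image of $\cS$ in the moduli space is totally geodesic and contains a special point, so it is special. The family is split.

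Suppose that $\cA'_s$ is isogenous to $A_0$, and let $M$ be the Mumford--Tate group of $A_0\times\cA'_o$. The generic Mumford--Tate group of $\cA'$ maps isogenously onto the product of its adjoint group and its abelianization. The Hodge structures that $s^{(j)}$ induces on representations of this product are representations of $M$. Hence the Mumford--Tate group of $A_0\times\cA'_o\times\cA'_{s^{(j)}}$ is a central cover of $M$ of bounded degree. There are finitely many such covers, and the Hodge cocharacter lifts to each of them in at most one way. As the conjugates of the lift generate the cover, the cover has only finitely many representations of given dimension and of type $\{(-1,0),(0,-1)\}$.
\end{proof}

Passing from $\cA'$ to $\cA$ does not change the dimensions in \eqref{eq:ws}.

\subsection{Sequences}
We fix a non-principal ultrafilter on $\mathbb N$. From now on, numbers, points, varieties and fields are sequences of such objects unless they are called \emph{fixed}, and assertions about them are meant to hold for almost all indices. Dimensions of varieties are always bounded.

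The sequences of elements of a sequence of fields form a field, the ultraproduct. Zariski closures, generic points and transcendence degrees refer to these ultraproducts. Thus a point of a fixed variety is generic if it avoids every fixed proper closed subset. For an algebraic point $s$, we distinguish the sequence of number fields $K(s)$ from the subfield $K\{s\}$ of the ultraproduct that $s$ generates over the fixed field $K$.

Let $D\to\infty$ be a parameter. We write $a\preceq b$ if $a\le D^{\epsilon}b$ for every fixed $\epsilon>0$, and $a\prec b$ if $a\le D^{-\epsilon}b$ for some fixed $\epsilon>0$. A number $a$ is \emph{moderate} if $|a|\preceq1$ and \emph{negligible} if $|a|\prec1$. For positive $a$ and $b$, exactly one of $a\preceq b$ and $b\prec a$ holds. If a quantity is bounded, moderate or negligible for every choice of an argument, then it is so uniformly, as one sees by making an almost extremal choice. A diagonal argument gives the following.
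\begin{enumerate}[label=(S\arabic*)]
\item Countably many moderate numbers have a moderate upper bound.
\item A decreasing countable chain of sets of non-negligible probability has a common subset of non-negligible probability.
\end{enumerate}

\subsection{Moderate subvarieties}\label{sec:moderate}
Let $A$ be an abelian variety over a number field $F$ over which all its endomorphisms are defined. We embed $A$, with bounded degree and in a projective space of bounded dimension, by a symmetric line bundle $L$. Let $\eta_v$ be the logarithmic distance between the canonical metric and the Weil metric of $L$ at the place $v$, and put $n_v=[F_v:\Q_v]/[F:\Q]$. We assume that
\begin{equation}\label{eq:H}
\textstyle\sum_vn_v\eta_v\preceq1.
\end{equation}
This holds for the fiber of a fixed abelian scheme over a generic point of moderate height: apply Tate's limit argument to the duplication formulas over the function field.

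A subvariety $X$ of a power of $A$ is \emph{moderate} if its degree is. Its height is $h(X)=\bar L^{\dim X+1}\cdot X$, where the bar denotes canonical metrics. A homomorphism between powers of $A$ is moderate if its norm is. We write $[X]$ for the abelian subvariety generated by $X-X$; it is moderate if $X$ is. A moderate multiple of the orthogonal projector $\pr_{A'}$ onto a moderate abelian subvariety $A'$ is an endomorphism.

We use the geometric and arithmetic B\'ezout theorems \cite{BGS} in the following form. Starting from moderate varieties of height at most $h$, one may take components of intersections, singular loci, and images, preimages and critical loci of moderate homomorphisms. The results are moderate, have height $\preceq1+h$, and are defined over a moderate extension of the original field.

Consequently, there is a smallest irreducible moderate variety through a given point $x$ that is defined over a moderate extension of $F$. We call it the \emph{Galois locus} of $x$. If we also demand moderate height, we obtain the \emph{moderate locus}. Both are smooth at $x$, and both commute with moderate homomorphisms. The Galois locus has height $\preceq1+\hat h(x)$, because its equations are the forms of moderate degree that vanish at moderately many conjugates of $x$.

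Given an ample class, we identify real N\'eron--Severi classes with Hermitian forms on the Lie algebra and with self-adjoint real endomorphisms. Semipositive classes are nef for their canonical metrics.

\section{Height bounds in a fiber}\label{sec:height}

The aim of this section is the following statement.

\begin{prop}\label{prop:fiber}
Let $A$ be as in Section \ref{sec:moderate}. Let $x$ be a point of an algebraic subgroup $B$ of a power of $A$, and let $X$ be its moderate locus. Then $\dim[X]\le\dim X+\dim B$.
\end{prop}

\subsection{Auxiliary sections}
Let $h_1\succ\dots\succ h_t\ge1$ be integers. Let $X=\prod X_i$ be a $d$-dimensional product of moderate varieties with $h(X_i)\preceq h_i$, and let $(x_i)$ be a smooth point with $\hat h(x_i)\preceq h_i$. Put $\bL=\sum L_i/h_i$, where $L_i$ is the polarization of the $i$-th factor. Let $N$ be a rational class such that $T\bar\bL\pm\bar N$ is nef for some moderate $T$.

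We consider sections $\tau$ of $nN$, where $n$ tends to infinity separately for each index of our sequences. Put $h(\tau)=\sum_vn_v\log\sup\lVert\tau\rVert_v$. The \emph{index} of $\tau$ is its order of vanishing at $(x_i)$ when the local coordinates of $X_i$ have weight $h_i$.

\begin{lem}\label{lem:roth}
Let $\epsilon^{-1}$ be moderate, and suppose that $\tau\ne0$ has index at least $\epsilon n$. Then some $x_i$ lies in a proper closed subset of $X_i$ of moderate degree, defined over any field of definition of $X$ and $\tau$, and of height
\[\preceq h_i\Bigl(\max\{h(\tau),0\}/n+\sum_j(1+h(X_j))/h_j\Bigr).\]
Here the $X_i$ may also lie in products of powers of $A$ with projective spaces.
\end{lem}

\begin{proof}
Choose finite linear projections $q_i:X_i\to\mathbb P^{\dim X_i}$ with moderate integer coefficients that are \'etale at $x_i$. The push-forward of $\operatorname{div}\tau$ is defined by a multihomogeneous polynomial $P$, whose index is at least that of $\tau$. Its degrees are at most $m_i=Cn/h_i$ with $C$ moderate. Its Mahler height is at most
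\[\deg\bigl(\textstyle\prod q_i\bigr)h(\tau)+n\bar N\cdot\prod(q_i^*\bar\cO(1))^{\dim X_i}.\]
Hence $h(P)\preceq\max\{h(\tau),0\}+n\sum(1+h(X_j))/h_j$.

Evertse's form \cite{Evertse} of Faltings' product theorem provides a constant $c$, depending only on the dimensions, with the following property. Suppose that $m_{i+1}/m_i\ge(2/\eta)^c$ and that $P$ has index at least $\eta\le1$ at a point for the weights $1/m_i$. Then this point lies in a proper product subvariety $\prod Z_i$ such that the degrees of the $Z_i$ and the degree of their field over that of $P$ are at most $(2/\eta)^c$, and
\[\textstyle\sum m_ih(Z_i)\le(2/\eta)^c\bigl(h(P)+\sum m_i\bigr).\]
We take $\eta=\epsilon/C$ and pull back the conjugates of a proper factor $Z_i$.
\end{proof}

\begin{lem}\label{lem:liouville}
There is a moderate $\epsilon^{-1}$ with the following property. If a non-zero tuple $\tau$ of sections of $nN$ has index at most $\epsilon n$, then a leading Taylor coefficient of $\tau$, viewed as a projective point, has height at most $h(\tau)+n\hat h_N((x_i))+(2t+1)n$.
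\end{lem}

\begin{proof}
Cut out $X_i$ transversally at $x_i$ by equations of moderate degree and of height $\preceq h_i$. The implicit function theorem inverts $q_i$ on $v$-adic polydiscs of radii $r_{i,v}\le1$ with $\sum n_v\log(1/r_{i,v})\preceq h_i$, in such a way that the coordinates of a suitable affine chart remain bounded.

At an infinite place, the flat K\"ahler form has a potential of size $O(1+\eta_v)$ on such a polydisc. After dividing the radii by $O(T(1+\eta_v))$, the flat diameters are so small that $N$ has a frame $e$ with $|\log\lVert e\rVert|\le\sum1/h_i$ on the product of the polydiscs. At a finite place, a polydisc maps into a translate of a formal fiber of the Raynaud uniformization \cite{BoL}, and there $N$ has a frame of constant norm. Now apply Cauchy's inequality and the product formula.
\end{proof}

At the origin of a moderate abelian subvariety, the same construction gives $\sum n_v\log(1/r_v)\preceq1$. We may translate these polydiscs to any point. Therefore, passing to a leading \emph{invariant} derivative of order $J$ increases heights by at most
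\begin{equation}\label{eq:cauchy}
CJ+2n\textstyle\sum1/h_i,\qquad C\text{ moderate}.
\end{equation}

We obtain sections over the ground field from Minkowski's theorem and Yuan's arithmetic version of Siu's inequality \cite[Theorem 2.2]{Yuan}. For nef $\bar P$ and $\bar Q$, they give non-zero sections
\begin{align}
\text{of }nP&\text{ with }h(\tau)\le-n\frac{\bar P^{d+1}}{(d+1)P^d}+o(n)&&\text{if $P$ is ample},\label{eq:HS}\\
\text{of }n(P-Q)&\text{ with }h(\tau)\le\frac{n\bar P^d\bar Q}{P^d-dP^{d-1}Q}+o(n)&&\text{if }P^d>dP^{d-1}Q.\label{eq:yuan}
\end{align}

For $0\le M\le\bL$, let $\rk(X,M)$ be the largest $a$ with $M^a\bL^{d-a}\cdot X\succeq\bL^d\cdot X$. At every infinite place,
\begin{equation}\label{eq:rank}
\binom da\frac{M^a\bL^{d-a}\cdot X}{\bL^d\cdot X}=\E\,e_a(M|T_xX).
\end{equation}
Here $e_a$ is the $a$-th elementary symmetric function of the eigenvalues relative to $\bL$, and $\E$ is the mean over $x\in X$ for the volume form of $\bL$. Negligible changes of $M$ do not affect the rank, so we may assume that $M$ is rational whenever we take sections.

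\subsection{Height scales}
We begin the proof of Proposition \ref{prop:fiber}. We may assume that $x\in A$. Put $A^0=0$ and $h_i=\lceil1+\hat h(x-\pr_{A^{i-1}}x)\rceil$. If $h_i\succ1$, let $A^i\supset A^{i-1}$ be a minimal moderate abelian subvariety with $\hat h(x-\pr_{A^i}x)\prec h_i$. After $r\le\dim A$ steps, the remaining height is moderate. We then put $h_{r+1}=1$ and $A^{r+1}=A$.

Let $A_i$ be the orthogonal complement of $A^{i-1}$ in $A^i$. A moderate multiple of $(\pr_{A_i})_i$ is an isogeny $A\to\prod A_i$. Let $(y_1,\dots,y_{r+1})$ be the image of $x$. Then $\hat h(y_i)\preceq h_i$. For $i\le r$, the height of $y_i$ modulo any proper moderate abelian subvariety of $A_i$ is $\succeq h_i$.

Put $x_i=(y_i,\dots,y_{r+1})$. Let $X_i$ be its moderate locus and $X_i'$ its Galois locus. For $i\le r$, let
\begin{itemize}
\item $X_i''$ be the smallest moderate variety through $x_i$ that has height $\prec h_i$ and is defined over a moderate extension of $F$;
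\item $Y_i\subset A_i$ be the smallest moderate variety through $y_i$ of height $\prec h_i$, with no condition on its field.
\end{itemize}
Thus $X_i'\subset X_i''\subset X_i$. We enlarge $F$ so that these three varieties are defined over it. Taking products over $i\le r$, we write
\[Y=\prod Y_i,\quad Y'=\prod X_i',\quad Y''=\prod X_i'',\quad A_Y=\prod A_i,\quad Z=X_{r+1}'=X_{r+1}.\]

The point $\bx=(x_1,\dots,x_{r+1})$ lies on $Y'\times Z$. Embed $\prod A_i$ into the ambient variety of $\bx$ by means of the first coordinate of each factor, and let $H_0$ be the Lie algebra of the image of $B$. Consider the singular values of the projection $H_0\to\Lie A_Y$ with respect to $\bL$. We replace the singular vectors with negligible singular value by their projections to $\Lie A_{r+1}$. This gives a space $H$ at negligible distance from $H_0$, which is still the image of a real endomorphism.

Let $M$ be the projector onto $H^\perp$. On the first $r$ factors, let $M_Y$ be the projector onto the orthogonal complement of the image of $H$. Since $\hat h_{\bL}(\bx)\preceq1$ and the repeated coordinates have negligible $\bL$-height, we have
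\begin{equation}\label{eq:small}
\hat h_{M_Y}(\bx)\le\hat h_M(\bx)\prec1.
\end{equation}
By the choice of $H$, the non-zero eigenvalues of $M$ on $A_{r+1}$ are not negligible. Therefore
\begin{equation}\label{eq:ranks}
\rk(A_Y,M_Y)+\rk([Z],M)\ge\dim A_Y+\dim[Z]-\dim B\ge\dim[X]-\dim B.
\end{equation}

\subsection{The large scales}

\begin{lem}\label{lem:V}
We have $\rk(Y,M_Y)\ge\rk(A_Y,M_Y)$.
\end{lem}

\begin{proof}
The height of $y_i$ modulo $[Y_i]$ is $\prec h_i$, so $[Y_i]=A_i$. Hence no non-zero invariant differential $\omega$ on $A_i$ vanishes identically on $Y_i$. Its zero locus on $Y_i$ is moderate and has height $\preceq1+h(Y_i)+h(\omega)$. By the minimality of $Y_i$, there is a moderate $C_0$ such that every non-zero vector in the conormal space $\mathcal N_i$ of $Y_i\subset A_i$ at $y_i$ has height at least $h_i/C_0$.

Suppose that the lemma is false. Let $j$ and $T$ be moderate, and put $N=\bL+TM_Y$ and $E=H^0(A_Y,nN)$. Let $E'\subset E$ consist of the sections that have index at least $jn$ along $Y$. Taking constant derivatives transversal to the $Y_i$, we find
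\[\dim E/E'\le O(1)\,h^0(Y,nN)\prod(jn/h_i)^{\dim A_i-\dim Y_i}.\]
As the ranks differ, this is at most $C_1j^{\dim A}T^{-1}\dim E$, with $C_1$ moderate and independent of $j$ and $T$. Given $j$, we choose $T$ such that $\dim E/E'\le\frac12\dim E$.

The points of $Y_i$ of height $\preceq1+h(Y_i)$ are Zariski dense, and their $N$-heights are negligible. We filter $E/E'$ by leading derivatives at such points. By \eqref{eq:cauchy}, each step has Arakelov degree at most $\eta n$, with $\eta$ negligible. The slope of $E$ is at least $-o(n)$ because $\bar N$ is nef. So the slope of $E'$ is at least $-\eta n-o(n)$, and $E'$ contains a non-zero section of height at most $\eta n+o(n)$.

Let $\tau$ be a leading term of this section along $Y$, of multidegree $(J_i)$. Then $jn\le\sum J_ih_i\preceq n$. By \eqref{eq:cauchy}, $\tau$ is a tuple of sections on $Y$ whose height is at most a negligible multiple of $n$. By Lemma \ref{lem:roth} and the minimality of the $Y_i$, its index at $(y_i)$ is less than $\epsilon n$ for every moderate $\epsilon^{-1}$. Lemma \ref{lem:liouville} and \eqref{eq:small} now give a non-zero vector in $\bigotimes\Sym^{J_i}\mathcal N_i$ of height at most $C_2n$, with $C_2$ moderate and independent of $j$ and $T$.

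Chen \cite{Chen} proved that $\hat\mu_{\max}(\bigotimes E_a)\le\sum(\hat\mu_{\max}(E_a)+\log\operatorname{rank}E_a)$ for Hermitian vector bundles $E_a$. Hence our vector has height at least
\[\sum J_i\Bigl(\frac{h_i}{C_0\dim A}-O(1)\Bigr)\ge\frac{jn}{2C_0\dim A}.\]
This is a contradiction if $j$ is large.
\end{proof}

\begin{lem}\label{lem:N}
We have $\dim Y'-\rk(Y',M_Y)\le\dim Y''-\rk(Y'',M_Y)$.
\end{lem}

\begin{proof}
Put $d=\dim Y''$ and denote the right-hand side by $\nu$. There are $\nu_i$ with sum $\nu$ such that $M_Y^{d-\nu}\prod(L_i/h_i)^{\nu_i}\succeq\bL^d$ on $Y''$. Replace $X_i''$ by the graph of a general linear projection to $\mathbb P^{\nu_i}$ with moderate integer coefficients, and $X_i'$ by its strict transform. Put
\[\Lambda=\textstyle\sum\cO_{\mathbb P^{\nu_i}}(1)/h_i,\qquad P=M_Y+\Lambda,\qquad\bL'=\bL+\Lambda.\]
Then $P^d\succeq\bL'^d$ and $\bar\bL'^{d+1}\prec\bL'^d$.

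By \eqref{eq:yuan}, there are a moderate $\eta^{-1}$ and a non-zero section of $n(P-2\eta\bL')$ over $F$ whose height is at most a negligible multiple of $n$. By Lemma \ref{lem:roth} and the minimality of the $X_i''$, its index at $(x_i)$, and hence along $Y'$, is less than $\epsilon n$ for every moderate $\epsilon^{-1}$.

Jacobian minors give vector fields on $X_i''$ with poles of moderate degree that span the tangent space at $x_i$. Taking a leading derivative along $Y'$, we see that $P-\eta\bL'$ is $\Q$-effective on $Y'$. Therefore $P^{d'}\ge\eta^{d'}\bL'^{d'}$ on $Y'$, where $d'=\dim Y'$. Now $\Lambda^{\nu+1}=0$, and $\bL-\Lambda$ is effective on $Y'$. Expanding $P^{d'}$ gives $M_Y^{d'-a}\bL^a\succeq\bL^{d'}$ on $Y'$ for some $a\le\nu$.
\end{proof}

\subsection{The moderate scale}

\begin{lem}\label{lem:E}
Let $M$ be any self-adjoint real projector with $\hat h_M(\bx)\prec1$. Then $\rk(Y'\times Z,M)\ge\rk(Y'\times[Z],M)$.
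\end{lem}

\begin{proof}
We argue by induction on the dimension of the image of $M$. If $M$ is negligible on $[Z]$, both sides equal $\rk(Y',M)$. So assume that it is not. Put $W=Y'\times Z$, $d=\dim W$ and $b=\rk(W,M)$. We divide all intersection numbers by the volume of the variety on which they are taken.

For $w=(y,z)\in W$, let $\Pi_w$ and $\Pi_z$ be the projectors onto $T_wW$ and $T_zZ$. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $M\Pi_wM$, and let $P_w$ be the projector onto the span of its first $b$ eigenvectors. At each infinite place, let $\mu$ be the probability measure with density proportional to $e_b=e_b(M|T_wW)$. By \eqref{eq:rank}, the means of $\lambda_{b+1}^{1/2}$ for the volume and for $\mu$ are negligible.

\emph{Step 1: we have $\E_\mu\tr(M\Pi_z)\succeq1$.} A moderate multiple of $\E\Pi_z$ is the endomorphism attached to the curve class $Z\cdot L^{\dim Z-1}$ \cite[\S5.4]{BL}. Its image is $[Z]$, and the product of its non-zero eigenvalues is at least $1$. So $\E\tr(M\Pi_z)\succeq1$, and in particular $b\ge1$. Expanding into principal minors gives $e_b\le e_b(M|T_yY')+O(\tr M\Pi_z)$. Hence
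\[(\E e_b)^2\le O\bigl(\E e_b(M|T_yY')+\E(e_b\tr M\Pi_z)\bigr).\]
Since $y$ and $z$ are independent, $\E e_b(M|T_yY')\,\E\tr(M\Pi_z)\le\E(e_b\tr M\Pi_z)$. The claim follows.

\emph{Step 2: small arithmetic intersections.} Let $T$ be moderate and $N=\bL+TM$. Apply \eqref{eq:HS} on $W$ over $F$. The factors of $W$ are Galois loci, so the section has index less than $\epsilon n$ by Lemma \ref{lem:roth}. Lemma \ref{lem:liouville} gives $\bar N^{d+1}\le CT^b$, with $C$ moderate and independent of $T$. As $T$ is arbitrary, $\bar M^a\bar\bL^{d+1-a}$ is negligible for $a>b$. It is moderate for all $a$.

On $W^2$, let $\bL_0$ and $M_0$ be the sums of the two pull-backs of $\bL$ and of $M$. Put $M_t=M_0+tR$, where $R(v,v')=2\operatorname{Re}M(v,v')$. This class is nef for $|t|\le1$. By the above, $\bar M_0^{2b+1}\bar\bL_0^{2d-2b}$ is negligible.

\emph{Step 3: comparison of measures.} Put $\Theta_t=M_t^{2b-1}\bL_0^{2d-2b}$ for $0\le t\le\frac12$. The arithmetic Hodge index theorem \cite[Theorem 1.3]{YZ}, extended to nef classes by continuity, says that $q(\bar\alpha,\bar\alpha')=\bar\alpha\bar\alpha'\bar\Theta_t$ is negative semidefinite on the integrable adelic classes with $\alpha\Theta_t=0$. We use it on a modification of $W^2$ on which the Gauss maps of $Z$ are morphisms.

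One such class is $\bar\alpha=\bar R-c_t\bar M_t$ with $c_t=R\Theta_t/M_t\Theta_t\in[-2,2]$. By Step 2, $q(\bar\alpha,\bar\alpha)$ is negligible. A second one is given by the functions $f=\psi(z)\psi(z')$ at the infinite places, where $\psi$ is the real or imaginary part of an entry of $\Pi_z-\E_\mu\Pi_z$ in an orthonormal basis. The Gauss map has moderate degree, so $q(f,f)$ is moderate. By the Cauchy--Schwarz inequality, $q(\bar\alpha,f)$ is negligible.

Put $m(t)=M_t\Theta_t$ and $I(t)=\sum_vn_v\int fM_t\Theta_t$. We have shown that the polynomial $I'm-Im'$ is negligible on $[0,\frac12]$, so its coefficients are negligible. On the other hand,
\[e_{2b}(M_t|T_wW\oplus T_{w'}W)=e_be_b'\det(1-t^2P_wP_{w'})+O(\lambda_{b+1}^{1/2}+\lambda_{b+1}'^{1/2}).\]
Hence, up to a negligible error, the coefficient of $t$ in $I'm-Im'$ is
\[-2m(0)^2\textstyle\sum_vn_v\tr\bigl((\E_\mu\psi P_w)^2\bigr).\]
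So there is an infinite place at which all the matrices $\E_\mu(\psi P_w)$ are negligible. We work at this place.

\emph{Step 4: a common tangent direction.} We have $\tr(M\Pi_zM(1-P_w))\le d\lambda_{b+1}$. Taking means and using Step 3, we find that
\[\tr\bigl(M(\E_\mu\Pi_z)M(1-\E_\mu P_w)\bigr)\prec1.\]
By Step 1, the largest eigenvalue of $\E_\mu P_w$ is negligibly close to $1$.

Define a self-adjoint $Q$ by
\[\tr(QS)=b\,(MSM)M^{b-1}\bL^{d-b}/M^b\bL^{d-b}\]
for all Hermitian $S$. As the right-hand side is a pairing with a real curve class, $Q=MQM$ is a real endomorphism. Differentiating \eqref{eq:rank} shows that $Q-\E_\mu P_w$ is negligible. Let $M'$ be the spectral projector for the largest eigenvalue of $Q$, let $c\ge1$ be its rank, and put $M''=M-M'$. Then $\E_\mu\tr M'(1-P_w)$ is negligible. Therefore so is $\E_\mu e_a(M''|T_wW)$, where $a=b-c+1$.

The density of $M''^aM^{b-a}\bL^{d-b}$ is bounded by a constant times each of $e_b$ and $e_a(M''|T_wW)$. So this intersection number is negligible. By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $M-\eta\bL$ is pseudo-effective on a general complete intersection $W\cdot\bL^{d-b}$ for some moderate $\eta^{-1}$. Hence $M''^a\bL^{d-a}$ is negligible too, that is, $\rk(W,M'')\le b-c$. By induction,
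\[\rk(Y'\times[Z],M)\le\rk(Y'\times[Z],M'')+c\le\rk(W,M'')+c\le b.\qedhere\]
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:fiber}]
Let $w_i$ be the dimension of the image of $X_i''$ under the map that forgets $y_i$. By minimality, this map has its generic rank at $x_i$, both on $X_i''$ and on $X_i$. Hence $\dim X_i''-w_i\le\dim X_i-\dim X_{i+1}$.

The fiber of $X_i''$ through $x_i$ has height $\prec h_i$, so it contains $Y_i\times\{x_{i+1}\}$. The latter variety is therefore a proper component of the intersection of $X_i''$ with $w_i$ hyperplanes in the repeated coordinates and some hypersurfaces of moderate degree. On the repeated coordinates, $M_Y$ coincides with $\bL$. Thus $\rk(Y'',M_Y)\ge\rk(Y,M_Y)+\sum w_i$. Lemmas \ref{lem:V} and \ref{lem:N} now give
\[\dim Y'-\rk(Y',M_Y)\le\dim X-\dim Z-\rk(A_Y,M_Y).\]
Since $M_Y\le M$ vanishes on $[Z]$, Lemma \ref{lem:E} and \eqref{eq:rank} give
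\[\dim Y'+\dim Z\ge\rk(Y'\times[Z],M)\ge\rk(Y',M_Y)+\rk([Z],M).\]
We combine these two inequalities with \eqref{eq:ranks}.
\end{proof}

\section{Galois orbit bounds}\label{sec:galois}

\subsection{Conjugates in one fiber}
We keep the notation of Section \ref{sec:moderate}. The algebraic numbers of moderate degree over $F$ form an algebraically closed subfield $\mathcal C$ of the ultrapower of $\Qb$.

\begin{prop}\label{prop:orbit}
Let $x$ be a point of an algebraic subgroup $B\subset A$, and let $X$ be its Zariski closure over $\mathcal C$. Then $\dim[X]\le\dim X+\dim(B\cap[X])$.
\end{prop}

Note that $X$ has bounded degree but arbitrary height.

\begin{proof}
Let $X'\subset X$ be the Galois locus of $x$. After a moderate extension of $F$, and after adding a finite group to $B$, we may assume that $X$, $X'$ and $B$ are defined over $F$.

The map $y\mapsto T_yX+\Lie[X']$ is a rational map on $X$ over $\mathcal C$. Where $X\to A/[X']$ has maximal rank, it is locally constant along the fibers. So it is constant on $X'$, and its value at $x$ is defined over $F$. As $x$ is generic over $\mathcal C$, the map is constant on $X$. Thus
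\begin{equation}\label{eq:gauss}
T_{x'}X+\Lie[X']=\Lie[X]\quad\text{for every conjugate $x'$ of $x$.}
\end{equation}

We claim that for each fixed $m$ there is a tuple $\bx=(x_1,\dots,x_m)$ of conjugates, with Galois locus $X'_m$, such that
\begin{equation}\label{eq:tuple}
T_{\bx}X^m+\Lie[X'_m]=\Lie[X]^m.
\end{equation}
Suppose that $x_1,\dots,x_{m-1}$ have been found and that no conjugate $x'$ can serve as $x_m$. The projection $[X'_m]\to[X'_{m-1}]$ is surjective. Hence for each $x'$ there is a moderate homomorphism $(f,e)$ on $A^{m-1}\times A$, with kernel component $[X'_m]$, such that
\[f(x_1,\dots,x_{m-1})+ex'\text{ has moderate degree and }e(T_{x'}X)\ne e(\Lie[X]).\]
There are only moderately many homomorphisms of a given moderate norm. So one pair $(f,e)$ serves a non-negligible proportion of the conjugates. If $x'$ and $x''$ are two of them, then $e(x''-x')$ has moderate degree. It therefore stabilizes $eX'$, which is the Galois locus of both $ex'$ and $ex''$. It follows that $ex$ has moderately many conjugates modulo the stabilizer of $eX'$. So $eX'$ is a coset and $e(T_{x'}X')=e(\Lie[X'])$. This contradicts \eqref{eq:gauss} and proves the claim.

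Let $X_m\supset X_m'$ be the moderate locus of $\bx$. By \eqref{eq:tuple}, the dimension of $X^m\cap(\bx+[X_m])$ at $\bx$ is at most $m\dim X-m\dim[X]+\dim[X_m]$. Replace the coefficients of the equations of $X$, say $c$ in number, by variables. The intersection then becomes a moderate variety of moderate height, and its image in $A^m$ contains $X_m$. Hence
\[\dim X_m\le c+m\dim X-m\dim[X]+\dim[X_m].\]
The differences $x_i-x_1$ lie in $B\cap[X]$. So Proposition \ref{prop:fiber} gives
\[\dim[X_m]\le\dim X_m+\dim A+m\dim(B\cap[X]).\]
We add the two inequalities and take $m>c+\dim A$.
\end{proof}

\subsection{Conjugates of a fiber modulo a prime}\label{sec:regular}
Let $A_0$ be a fixed abelian variety over a sufficiently large fixed number field $K$. Let $\cG_\ell$ be the Zariski closure over $\Z_\ell$ of its $\ell$-adic Galois image. We use the following facts.
\begin{itemize}
\item The adelic Galois image is the product of the $\ell$-adic ones \cite{Serre}.
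\item The generic fiber of $\cG_\ell$ is connected and reductive, $\cG_\ell$ itself is reductive for large $\ell$, and the Galois image has bounded index in $\cG_\ell(\Z_\ell)$ (Serre and Wintenberger; see \cite[Theorem 1.2]{Zywina}).
\item For a set of primes $\mathfrak p$ of density one, the Frobenius generates a Zariski dense subgroup of a maximal torus for every $\ell$ prime to $\mathfrak p$. The multiplicative relations between its eigenvalues form one of finitely many lattices \cite[Section 2]{Zywina}.
\end{itemize}
We call such a prime \emph{regular} if it has degree one. It then embeds $K$ into $\Q_p$. Let $\Sigma$ be the set of $K$-embeddings $\Qb\to\Qb_p$, with its natural probability measure.

\begin{prop}\label{prop:spread}
Let $A$ be a polarized abelian variety whose field of moduli does not have moderate degree, and let $A_0\to A$ be an isogeny of degree $n\le D^{O(1)}$. Let $\mathfrak p$ be regular, with $p$ moderate and prime to $3n$. Then every isomorphism class of polarized abelian varieties over $\bar{\mathbb F}_p$ is the reduction of $\sigma A$ only for a negligible set of $\sigma\in\Sigma$.
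\end{prop}

\begin{proof}
The variety $A$ corresponds to a lattice $\Lambda$ in the rational prime-to-$p$ Tate module of $A_0$, and its conjugates correspond to the Galois orbit of $\Lambda$. Their polarizations all pull back to the same class on $A_0$.

Let $\mathsf f$ be the Frobenius endomorphism at $\mathfrak p$. Let $\Delta$ be the discriminant of its minimal polynomial times a sufficiently divisible fixed integer; it is moderate. There is a surjective homomorphism $\nu$, with bounded exponents, from the torus $\Q[\mathsf f]^\times$ onto the torus generated by $\mathsf f$. For $\ell\mid n$, let $Z_\ell$ be the image under $\nu$ of the group of units in $1+\Delta\Z_\ell[\mathsf f]$. Then $Z_\ell\subset\cG_\ell(\Z_\ell)$. After replacing $\nu$ by a bounded power, $Z=\prod Z_\ell$ lies in the Galois image.

Reduction is boundedly many to one on each orbit $Z\Lambda'$. Indeed, consider the prime-to-$p$ self-quasi-isogenies $\alpha$ of the reduction of $A_0$ that preserve the polarization and satisfy $\alpha\Lambda'\in Z\Lambda'$. They commute with $Z$, so they form a group. This group acts on the finite set $Z\Lambda'$ with finite stabilizers. It is therefore a finite subgroup of $\mathrm{GL}_{2g}(\Q_3)$ and has bounded order. It now suffices to show that the mean of $|Z\sigma\Lambda|^{-1}$ is negligible. This mean is the probability that $\sigma^{-1}z\sigma$ stabilizes $\Lambda$, for random $z\in Z$ and random $\sigma$ in the Galois image.

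Let $a_\ell\ge0$ be minimal with $\ell^{a_\ell}\cG_\ell(\Z_\ell)\Lambda_\ell\subset\Lambda_\ell$. The orbit of $\Lambda$ has at most $\prod\ell^{8g^2a_\ell}$ elements, so $\prod\ell^{a_\ell}$ is not moderate. A suitable matrix entry of $\ell^{a_\ell}\gamma$ in a basis of $\Lambda_\ell$ is a linear form $f(\gamma)$ that takes a unit value on $\cG_\ell(\Z_\ell)$ and is divisible by $\ell^{a_\ell}$ on the stabilizer of $\Lambda_\ell$. We claim that the function
\[F(\sigma,\alpha)=f(\sigma^{-1}\nu(1+\Delta\alpha)\sigma)\]
has supremum at least $|\Delta|_\ell^{O(1)}$ on $\bar\Z_\ell$-points.

To see this, let $e_\chi$ be the eigenprojectors of $\mathsf f$; the $\Delta e_\chi$ are integral. The eigenvalues of $1+\Delta\alpha$ take all unit values congruent to $1$ modulo $\Delta^2$, and those of $\nu(1+\Delta\alpha)$ are distinct monomials of bounded degree in them. So it suffices to bound the supremum of the $f(\sigma^{-1}e_\chi\sigma)$ from below.

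Suppose that $\cG_\ell$ is reductive. By the Iwasawa decomposition, we may assume that $e_\chi=ue^0_\chi u^{-1}$, where the $e_\chi^0$ belong to a maximal torus over $\bar\Z_\ell$ and $u$ lies in the unipotent radical of a Borel subgroup containing it. Then $u=\sum e_\chi e_\chi^0$, so $\Delta u$ is integral. The polynomial curve $\exp(t\log u)$ is integral for $|t|\le|\Delta|_\ell^{O(1)}$. Hence replacing $e_\chi$ by $e^0_\chi$ changes the supremum by a factor $|\Delta|_\ell^{O(1)}$ at most. For the $e_\chi^0$, the supremum is at least $1$, since the conjugates of a maximal torus are dense in the special fiber. For the finitely many other $\ell$, we use a reductive model over a fixed extension of $\Q_\ell$ and absorb the resulting constants in $\Delta$. This proves the claim.

A function of bounded degree and supremum $1$ on the product of $\cG_\ell$ with an affine space is divisible by $\ell^a$ with probability at most $C\ell^{-\epsilon a}$, where $C$ and $\epsilon>0$ are fixed. Indeed, for large $\ell$ its reduction vanishes with probability $O(1/\ell)$ by the Lang--Weil estimate, and it vanishes to bounded order at each point, so that Weierstrass preparation applies on each residue disc. For the remaining $\ell$, one uses smaller discs and compactness. We apply this to $F$ after clearing a power of the norm of $1+\Delta\alpha$. The probability in question is then at most $\Delta^{O(1)}\prod_{\ell\mid n}C'\ell^{-\epsilon a_\ell}$ with $C'$ fixed, and this is negligible.
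\end{proof}

\section{Frobenius structures}\label{sec:frob}

Let $\cA\to\cS$ be a fixed split family over $K$, spread out over a localization of $\cO_K$. Let $\mathfrak p$ be a prime of degree one such that $p$ is moderate and unbounded. Let $\cO=W(\bar{\mathbb F}_p)[\varpi]$, where $\varpi^e=p$ and $e$ is fixed, and let $\varphi$ be the Frobenius automorphism that fixes $\varpi$.

We denote the ultraproduct of the fields $\cO[1/p]$ by $\Omega$. The elements whose valuation is bounded from below form a valuation ring. We write $y\mapsto\tilde y$ for the map to its residue field $\tilde\Omega$. So $\tilde y$ records $y$ modulo every fixed power of $\varpi$. The field $\tilde\Omega$ is complete and discretely valued.

We now use $\cE$ and $\cH$ for the de Rham realizations. Up to a twist, $\cE_u$ is the first cohomology of the extension of the dual of $\cA_s$ by $\mathbb G_m$ that $x$ defines. This extension is the complement of two sections in a $\mathbb P^1$-bundle. Thus $\cE$ is an $F$-crystal.

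Let $U\subset\cA$ be a fixed affine open set with \'etale coordinates $t_a$ on which $\cE$ is free. If $u,u'\in U(\cO)$ and $u'\equiv u^p$ modulo $\varpi$, the Frobenius is a matrix $\Phi(u,u'):\cE_{u'}\to\cE_u$. It is horizontal in $(u,u')$ on each residue disc. We normalize it to act trivially on $\cE/\cH$; then $p\Phi$ and $\Phi^{-1}$ are integral.

\begin{lem}\label{lem:degree}
For fixed $n$, the matrix $p\Phi(u,u')$ is congruent modulo $\varpi^n$ to a matrix of polynomials in $(u,u')$ of degree $O(p)$.
\end{lem}

\begin{proof}
Let $\mathsf F$ be the Frobenius lift $t_a\mapsto t_a^p$. By Newton iteration, it is given modulo $p^n$ by polynomials of degree $O(p)$. Parallel transport from $u'$ to $\mathsf F(u)$ is given modulo $\varpi^n$ by a fixed Taylor polynomial. So it suffices to treat $p\Phi(u,\mathsf F(u))$. For this, we bound its order of pole modulo $p^n$ along each boundary divisor of a fixed normal projective closure of $U$ with ample boundary.

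By semistable reduction in characteristic zero, such a divisor is dominated by a smooth divisor on a fixed smooth variety $U'$, generically finite over $U$, over which our family has a semistable model with locally free logarithmic de Rham cohomology. This persists modulo large primes. Let $\mathsf F'$ be the Frobenius lift that raises coordinates of $U'$, including an equation of the divisor, to the $p$-th power. It acts on this cohomology without poles, by the comparison with logarithmic crystalline cohomology \cite[Theorem 6.4]{Kato}. Our matrix is obtained from the matrix of this action by a fixed change of basis, its pull-back under $\mathsf F'$, and a Taylor polynomial of order $n$ in the $t_a^p-\mathsf F'^*t_a$. Modulo $p^n$, the pull-back of a fixed function under $\mathsf F'$ has a pole of order $O(p)$. The lemma follows.
\end{proof}

Let $\Sigma'\subset\Sigma$ be non-negligible. For a tuple $\xi$ of locally constant functions on $\Sigma'$, let $\Loc\xi$ be the Zariski closure over $\Omega$ of the set of its values. If $\xi$ has bounded denominators, we define $\Loc\tilde\xi$ over $\tilde\Omega$ in the same way. By Noetherianity and (S2), we can shrink $\Sigma'$ so that, for countably many given tuples, these loci do not change when we pass to a further non-negligible subset. We always assume this. The loci are then geometrically irreducible, and (S2) has the following consequences.
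\begin{enumerate}[label=(L\arabic*)]
\item After shrinking $\Sigma'$, a given non-zero rational function on $\Loc\tilde\xi$ has bounded valuation at all values of $\tilde\xi$.
\item A rational map from $\Loc\tilde\xi$ to a projective space is constant if, for each fixed $n$, it takes moderately many values modulo $\varpi^n$ on $\Sigma'$.
\item There are $\sigma_1,\dots,\sigma_m\in\Sigma'$ at which the values of $\xi$, and also those of $\tilde\xi$, are independent generic points of their loci over given countable fields.
\end{enumerate}

\begin{defn}
A \emph{framed point} is a tuple $\xi=(s,x,\rho,\beta)$ of functions on $\Sigma'$ with the following properties. The pair $u=(s,x)$ lies in $\cA(\cO)$. The map $\rho:\cH_s\to\cO^{2g}$ is an isomorphism under which the Frobenius has a matrix over $\Q_p$ that does not depend on $\sigma$. The vector $\beta\in\cE_u$ is a Frobenius invariant lift of $1$.
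\end{defn}

Together, $\rho$ and $\beta$ give a trivialization $\varrho$ of $\cE_u$ with
\begin{equation}\label{eq:frame}
\Phi(u,\varphi u)=\varrho^{-1}\Phi_0\,\varphi(\varrho)
\end{equation}
for a constant matrix $\Phi_0$ over $\Q_p$. On the bundle of all trivializations of $\cE$, let $\theta=(\nabla\varrho)\varrho^{-1}$ be the connection form.

\begin{lem}\label{lem:field}
Let $\xi$ be a framed point such that $\tilde u$ is not constant. Then $\Loc\tilde\xi$ carries a rational vector field $\partial$ such that $\partial u\ne0$ and $\theta(\partial)$ is constant.
\end{lem}

\begin{proof}
Put $m=(2g+1)^2$, $\xi_i=\varphi^i\xi$ and $\Phi_i'=\Phi(u_i,u_{i+1})$. Let $W$ be the locus of the reduction of $(u_0,\dots,u_m,\Phi'_0,\dots,\Phi'_{m-1})$. We claim that, at its generic point, $W$ has a non-zero tangent vector along which all $\Phi_i'$ are horizontal.

Otherwise, there are $(m+1)\dim U$ equations of $W$ whose Jacobian along the horizontal directions does not vanish on $W$. By (L1), we may assume that its $\varpi$-adic valuation is at most a fixed $n_0$. For fixed $n>2n_0+e+1$, substitute the polynomials of Lemma \ref{lem:degree} for the $\Phi_i'$. We get a square system of equations of moderate degree on $U^{m+1}$. By Hensel's lemma, each value of $(u_0,\dots,u_m)$ is congruent modulo $\varpi^{n-n_0-e}$ to a simple zero of this system. By B\'ezout's theorem, there are moderately many such zeros. So $\tilde u$ is constant by (L2), a contradiction.

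Lift the tangent vector to the locus of $(\tilde\xi_0,\dots,\tilde\xi_m)$, and call its components $v_i$. By \eqref{eq:frame}, we have $\theta(v_i)=\Phi_0\theta(v_{i+1})\Phi_0^{-1}$, and some $v_i$ has non-zero image in $\cA$.

Let $\gamma$ be the image under $\theta$ of the tangent space of $\Loc\tilde\xi$, and let $\Psi=\operatorname{Ad}(\Phi_0)\circ\varphi$. For dimension reasons, the intersection $\mathfrak h$ of any $m+1$ consecutive spaces $\Psi^a\gamma$ is the largest $\Psi$-stable subspace of $\gamma$. Hence $\varphi^{-i}\theta(v_i)\in\mathfrak h$. So the subspace $\theta^{-1}(\mathfrak h)$ of the tangent space maps onto $\mathfrak h$ and has non-zero image in $\cA$.

It remains to show that $\mathfrak h$ is constant. By Lang's theorem, the residue field of $\tilde\Omega$ is strongly difference-closed. The Dieudonn\'e--Manin theorem \cite[Theorem 14.6.3]{Kedlaya} therefore gives a fixed $a\ge1$ and a basis in which $\Psi^a$ is $\varphi^a$ times a diagonal matrix of powers of $\varpi$. In this basis, every stable subspace is defined over the fixed field of $\varphi^a$. The integers of that field have moderately many classes modulo $\varpi^n$, so (L2) applies.
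\end{proof}

\section{Functional transcendence}\label{sec:trans}

We use the following case of the Ax--Schanuel theorem for periods.

\begin{thm}[Bakker--Tsimerman {\cite[Theorem 1.1]{BT}}]\label{thm:BT}
Consider an admissible graded-polarizable variation of integral mixed Hodge structures, a non-constant holomorphic germ $u(t)$ in its base, and a flat frame $\varrho_0(t)$ along it. If the connected monodromy group of the Zariski closure of the germ has dimension $c$, then $\td_\C\C(u,\varrho_0)\ge c+1$.
\end{thm}

\begin{prop}\label{prop:schanuel}
Let $\xi$ be a framed point such that $G(\Loc\tilde s)$ is a product of some of the $G_j$. Suppose that $x=0$, or that $\Loc s$ and $\Loc\tilde s$ have the same Zariski closure over $K$. Then $\dim\Loc\tilde\xi\ge\dim G(\Loc\tilde u)$.
\end{prop}

\begin{proof}
We argue by induction on the right-hand side, and may assume that $\tilde u$ is not constant. Let $\partial$ be as in Lemma \ref{lem:field}, with $\theta(\partial)=Y$. Embed a countable field of definition into $\C$ over $K$, and take an integral curve $\xi(t)$ through a very general point. Then $\varrho_0=e^{-tY}\varrho$ is flat. Let $W$ be the Zariski closure of $u(t)$. The group $G(W)$ is not trivial.

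Let $\lambda_1,\dots,\lambda_a$ be a basis of the additive group generated by the eigenvalues of $Y$. We apply Theorem \ref{thm:BT} to the germ $(u(t),e^{\lambda_1t},\dots,e^{\lambda_at})$ and to the sum of $\cE$ with $a$ Kummer variations. For reasons of weight, the monodromy group is $G(W)\times\mathbb G_a^a$. With $k_0=\C(t,e^{\lambda_1t},\dots,e^{\lambda_at})$, we obtain
\begin{equation}\label{eq:AS}
\td_{k_0}k_0(\xi)\ge\dim G(W).
\end{equation}

The group $G(\pi W)$ is normal in $G(\Loc\tilde s)$. So it equals $\prod_{j\notin I}G_j$ for some $I$. Let $\epsilon$ be a sufficiently divisible multiple of the projector onto the complement of $A(W)$, composed with the projector onto $\cA_I$. Then $u'=(s_I,\epsilon x)$ is constant on $W$. Since $W$ contains a very general point, the second projector does not change the point to which it is applied. By \eqref{eq:ws},
\[\dim G(\Loc\tilde u')=\dim G(\Loc\tilde u)-\dim G(W).\]

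By our hypothesis, $\epsilon$ is also defined before reduction. So $u'$ underlies a framed point $\xi'$ of $\cA_I$, with lift $\epsilon\beta$. Its trivialization is the restriction of $\rho$, whose image is a sub-isocrystal; in our application this image comes from an abelian subvariety of $A_0$, and we include in the notion of a framed point that it is defined over $\Q_p$ and independent of $\sigma$ for every $I$. Along the integral curve, $u'$ is constant and $\varrho_0$ is flat, so $\xi'(t)$ has coordinates in $k_0$. By \eqref{eq:AS}, the generic fiber of $\Loc\tilde\xi\dashrightarrow\Loc\tilde\xi'$ has dimension at least $\dim G(W)$. We conclude by induction.
\end{proof}

The reduction $\tilde x$ may satisfy linear relations that $x$ does not. The next lemma compensates for them.

\begin{lem}\label{lem:special}
Let $E$ be a valued field, finitely generated over a trivially valued field $k$ of characteristic zero, with residue field $\tilde E$. Let $A$ be an abelian variety that is defined over $k$ together with its endomorphisms. Let $y\in A(E)$ reduce to $0$, and let $w\in\Lie A\otimes E$. Suppose that for all $f\in\End A$ and all $n$, the vector $fw$ agrees with the formal logarithm of $fy$ modulo the $n$-th power of the ideal generated by the local coordinates of $fy$. Then
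\[\td_kE\ge\td_k\tilde E+\dim B(y).\]
\end{lem}

\begin{proof}
We argue by induction on the rank of the valuation, which is finite. In rank zero, $y=0$. Otherwise, let $E_1$ be the residue field of the coarsening of rank one, and let $y_1$ be the image of $y$. The hypothesis passes to $y_1$, so $\td_kE_1\ge\td_k\tilde E+\dim B(y_1)$.

Choose $f$ whose kernel contains $B(y_1)$ with finite index. Then $fy$ reduces to $0$ in $E_1$, and $fw$ is the sum of its logarithmic series in the completion of $E$ for the coarsening. Lift a transcendence basis of $E_1/k$ and embed $E$ into the Hahn field $\bar E_1((t^{\mathbb R}))$, with the derivation $t\,d/dt$. A constant coset that contains $fy$ also contains $0$. Ax's theorem \cite{Ax} says that a point and its logarithm generate, over the constants, a field whose transcendence degree is at least the dimension of the smallest constant coset containing the point. Hence
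\[\td_kE-\td_kE_1\ge\dim B(fy)=\dim B(y)-\dim B(y_1).\qedhere\]
\end{proof}

If $p$ is unbounded and the ramification index is at most $\sqrt p$, then the $p$-adic logarithm satisfies the hypothesis on $w$. This holds for the valuation of the ultraproduct and for the coarsening defined in Section \ref{sec:frob}.

\section{Proof of Theorem \ref{thm:main}, Theorem \ref{thm:scheme} and Corollary \ref{cor}}\label{sec:proof}

\subsection{Algebraic points}

\begin{prop}\label{prop:core}
Let $\cA\to\cS$ be a fixed split family, and let $V\subset\cA$ be a fixed irreducible subvariety over $\Qb$ such that $\pi V$ is Hodge generic. Let $u=(s,x)$ be a generic sequence of algebraic points of $V$ such that $\cA_s$ is isogenous to a fixed $A_0$ and $x$ lies in an algebraic subgroup $B\subset\cA_s$. Then $\delta(V)\le\dim B$.
\end{prop}

\begin{proof}
We argue by induction on $\dim V^{\ws}$. Let $K$ be a sufficiently large fixed number field.

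Suppose first that $\pi V$ is a point. Let $D\to\infty$ so slowly that $x$ avoids the finitely many proper subvarieties of $V$ whose degree, height and field degree are at most $D$. Then $V$ is the moderate locus of $x$, and Proposition \ref{prop:fiber} gives the claim.

Now let $\dim\pi V>0$, and put $D=[K(s):K]$. By the theorem of Masser and W\"ustholz \cite{MW}, there is an isogeny $\phi:A_0\to\cA_s$ of degree $(2D)^{O(1)}$. It follows that $h(s)=O(\log2D)$; see \cite[Lemma 4.1]{Dill}. So $D\to\infty$ by Northcott's theorem, and \eqref{eq:H} holds with $F=K(s)$. We may assume that $B$ is defined over $F$.

\medskip\emph{Step 1: the degree of $x$.} For a fixed abelian subscheme $A'\subset A(V)$, let $\fib(A')$ be the dimension of the generic fiber of $V\to\cA/A'$. Let $\epsilon$ be an endomorphism with kernel component $A'$. Then
\[\delta(V)=\delta(\epsilon V)+\dim A'-\fib(A'),\qquad\dim B=\dim\epsilon B+\dim(B\cap A').\]
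By induction, we may therefore assume that
\begin{equation}\label{eq:minimal}
\fib(A')+\dim(B\cap A')<\dim A'\quad\text{whenever }0\ne A'\subset A(V).
\end{equation}
The variety $X$ of Proposition \ref{prop:orbit} lies in $V_s$ and contains a generic point of $V$. Hence $[X]$ comes from a fixed abelian subscheme of $A(V)$, and $\dim X\le\fib([X])$. By \eqref{eq:minimal}, $X$ is a point. So $[K(u):K(s)]$ is moderate.

\medskip\emph{Step 2: the prime.} Let $I$ be the set of $j$ such that $s_j$ has moderate degree. Put $G=\prod_{j\notin I}G_j$ and $d=\sum_{j\notin I}\dim\cS_j$. Then $d>0$. Each $\cA_{\{j\},s}$ is the image of a fixed factor of $A_0$ under an isogeny of degree $D^{O(1)}$. We choose a prime $\mathfrak p$, regular for all these factors, such that $p$ is moderate and unbounded and the following hold.
\begin{enumerate}[label=(\alph*)]
\item We have $p>[K(u):K(s)]^2$, and $p$ divides the degree of none of our isogenies.
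\item Every non-zero value of a fixed polynomial at a tuple of conjugates of $s_I$ is a unit at all places above $\mathfrak p$.
\item The field $K\{\sigma s\}$ is trivially valued for all $\sigma$ in a set $\Sigma'\subset\Sigma$ of measure at least $\frac12$.
\end{enumerate}
Each condition excludes only moderately many primes. In (b), each polynomial gives moderately many numbers of moderate degree and height. In (c), each fixed non-zero rational function $f$ on $\pi V$ satisfies
\[\sum_{\mathfrak p}\Pr(\sigma f(s)\text{ is not a unit})=O(\log D).\]
By (S1), we can treat all fixed polynomials and functions at once. So $\mathfrak p$ exists. By (a), $K(s)$ is unramified above $\mathfrak p$.

\medskip\emph{Step 3: the ramification of $\sigma x$ is bounded on $\Sigma'$.} Otherwise, for some $\sigma$, the Zariski closure of the set of conjugates of $\sigma x$ under inertia has a component $X$ of positive dimension. Choose conjugates $x_0,\dots,x_m$ that are independent generic points of $X$. The point $y=(x_a-x_0)_{a\ge1}$ reduces to $0$, and $B(y)=[X]^m$. Its logarithm lies in $\Lie(\sigma B\cap[X])^m$. Lemma \ref{lem:special}, with $k=K\{\sigma s\}$, gives
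\[m\dim X+m\dim(\sigma B\cap[X])+O(1)\ge m\dim[X].\]
For large $m$, this contradicts \eqref{eq:minimal}. So we are in the setting of Section \ref{sec:frob}, and we regard $u$ as the function $\sigma\mapsto\sigma u$ on $\Sigma'$.

\medskip\emph{Step 4: frames.} Let $\rho:\cH_s\to\cH(A_0)\otimes\cO$ be the inverse of the de Rham realization of $\sigma\phi$. All abelian subvarieties of $A_0$ are defined over $K$, so the image of each $\cA_{I'}$ under $\rho$ is defined over $\Q_p$ and independent of $\sigma$. An integral invariant lift $\beta$ exists, because extensions of $\Q_p/\Z_p$ by a $p$-divisible group split over $\bar{\mathbb F}_p$. This gives a framed point.

As $x$ is torsion modulo $\varpi$, there is also a canonical invariant lift $\beta_0\in\cE_u[1/p]$. Up to sign, its class in $\cE_u/F^0\cong\Lie\cA_s$ is the $p$-adic logarithm $\log x$ \cite[Example 3.10.1]{BK}. Its denominator need not be bounded. The vector $t=\rho(\beta-\beta_0)$ is Frobenius invariant, so each $\varphi^at$ is a constant linear function of $t$.

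The group $G$ is the pointwise stabilizer of its invariants in some tensor space. These invariants form a variation that is pulled back from $\cS_I$, and $\phi$ induces a morphism of Hodge structures from its fiber at $s_I$ to the corresponding tensor space of $A_0$. This is a Hodge class on a power of $\cA_{(s_I,o)}\times A_0$, where $o$ is a fixed algebraic point of the other factors. By Deligne's theorem \cite{Deligne}, it is absolute, so it is defined over a moderate extension of $K$. We shrink $\Sigma'$ so that $\sigma$ is constant on this extension and on $K(s_I)$. Then $\rho$ sends the $G$-invariant tensors to constants, and it respects the Hodge filtrations. Thus
\begin{equation}\label{eq:rho}
\text{given $s$, the frame $\rho$ varies in dimension at most $\dim G-d$,}
\end{equation}
both before and after reduction.

\medskip\emph{Step 5: Frobenius conjugates.} By (c), $\Loc\tilde s$ is Hodge generic. By Proposition \ref{prop:spread}, $\tilde s_j$ is not constant for $j\notin I$. So $G(\Loc\tilde s)=G$.

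Fix $n>2g^2+2g$ and a large integer $c$. Put $u_i=\varphi^{ci}u$ for $1\le i\le n$, and use bold letters for the resulting framed point of $\cA^n\to\cS^n$. We claim that $G(\Loc\tilde\bs)=G^n$. If not, Goursat's lemma gives $j,j'\notin I$ and a non-zero multiple $a$ of $c$ such that $\tilde s_j$ and $\varphi^a\tilde s_{j'}$ are algebraic over each other. For given $j$ and $j'$, this happens for at most one integer $a$. Otherwise, for some $a'>0$, each coordinate $y$ of $s_j$ would satisfy a non-trivial relation $Q(\tilde y,\varphi^{a'}\tilde y,\dots)=0$. Modulo $\varpi$, this is a non-trivial equation $\bar Q(y,y^{p^{a'}},\dots)=0$ of moderate degree, contrary to Proposition \ref{prop:spread}. So the claim holds for large $c$.

Proposition \ref{prop:schanuel} for the zero section and \eqref{eq:rho} give $\dim\Loc\tilde\bs=nd$. Together with (b), this shows that $\Loc\bs$ and $\Loc\tilde\bs$ have the same closure over $K$.

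\medskip\emph{Step 6: a lower bound.} Put $\mathbf A=A(\Loc\mathbf u)$ and $\zeta=(\bs,\boldsymbol\rho,\bx,\log\bx,t)$. We show that
\begin{equation}\label{eq:lower}
\dim\Loc\zeta\ge n\dim G+\dim\mathbf A.
\end{equation}
Put $\tilde{\mathbf A}=A(\Loc\tilde{\mathbf u})$. Let $\epsilon$ and $\epsilon'$ be sufficiently divisible fixed multiples of the projectors onto $\tilde{\mathbf A}$ and onto its complement. By Proposition \ref{prop:schanuel}, the reduction of $(\bs,\epsilon\bx,\boldsymbol\rho,\epsilon\boldsymbol\beta)$ has a locus of dimension at least $n\dim G+2\dim\tilde{\mathbf A}$. If we replace $\epsilon\boldsymbol\beta$ by its class modulo $F^0$, we lose at most $\dim\tilde{\mathbf A}$, and the tuple becomes a rational function of $\zeta$.

The point $\epsilon'\tilde\bx$ is a constant point of $\cA_I^n$. Lift it to a constant point $x_*$ over $\cO$. Choose $\sigma_1,\dots,\sigma_m$ as in (L3). Let $E\subset\Omega$ be generated over $K$ by the $\zeta(\sigma_a)$, $\Phi_0$, $x_*$ and $\log x_*$. Then
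\[\td_KE\le m\dim\Loc\zeta+O(1),\qquad\td_K\tilde E\ge m(n\dim G+\dim\tilde{\mathbf A}),\]
with a constant independent of $m$. By Step 5, the field generated by the $\bs(\sigma_a)$ is trivially valued. The point $y=(\epsilon'\bx(\sigma_a)-x_*)_a$ reduces to $0$, and $B(y)\supset(\epsilon'\mathbf A)^m$ by independence. So Lemma \ref{lem:special} gives
\[\td_KE\ge\td_K\tilde E+m(\dim\mathbf A-\dim\tilde{\mathbf A}).\]
Letting $m$ grow proves \eqref{eq:lower}.

\medskip\emph{Step 7: conclusion.} Write $u_i=(s^i,x_i)$. Let $A^{(i)}$ be the kernel component of the surjection
\[A(\Loc(u_1,\dots,u_i))\to A(\Loc(u_1,\dots,u_{i-1})).\]
It is a fixed abelian subscheme of $A(V)$, and $\dim\mathbf A=\sum\dim A^{(i)}$. Given $\bs$ and the earlier points with their logarithms, both $x_i$ and $\log x_i$ are determined modulo $A^{(i)}$ up to finitely many choices. Moreover, $u_i$ is a generic point of $V$, and $\rho_i(\log x_i)$ lies in the constant space $\Lie\phi^{-1}(B)$. With \eqref{eq:rho}, we obtain
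\[\dim\Loc\zeta\le n\dim G+2g+\sum_i\bigl(\fib(A^{(i)})+\dim(B\cap A^{(i)})\bigr).\]
By \eqref{eq:minimal} and \eqref{eq:lower}, at most $2g$ of the $A^{(i)}$ are non-zero.

If $A^{(i)}=0$, then a multiple of $x_i$ is a homomorphic image of the earlier points and of a constant point. Since the monodromy group is $G^n$, it lies in $\cA_I$. So there is a fixed $N\ge1$ with $Nx\in\cA_I$ on $V$. The points $Nx_i$ generate a field of transcendence degree at most $2g^2<n$ over the constants, whereas $\dim\Loc\bs=nd$. Hence some $s^i$ has transcendence degree $d$ over the constants and $Nx_i$.

So the projection $(s,x)\mapsto(s_I,Nx)$ has $d$-dimensional generic fiber on $V$. The closure $V'$ of its image satisfies $\dim V'^{\ws}=\dim V^{\ws}-d$, and therefore $\delta(V')=\delta(V)$. The abelian subvarieties of $A_0$ fall into finitely many isogeny classes, so the induction hypothesis applies to $V'$.
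\end{proof}

\subsection{Complex points}
We no longer use sequences. The following reduction is of the kind introduced by Barroero and Dill \cite{BD}.

\begin{prop}\label{prop:complex}
Let $V$ be an irreducible subvariety over $\Qb$ of a split family $\cA\to\cS$ such that $\pi V$ is Hodge generic. Suppose that the complex points $u\in V$ with $\dim\langle u\rangle\le b$ that lie in a fiber isogenous to a given complex abelian variety are dense for the $\Qb$-Zariski topology. Then $\delta(V)\le b$.
\end{prop}

\begin{proof}
We argue by induction on $\dim V$. If the algebraic points among the $u$ are dense, we apply Proposition \ref{prop:core} and \eqref{eq:ws}. So we may assume that the $\Qb$-Zariski closure $Y$ of each $u$ has positive dimension. Special subvarieties are defined over $\Qb$, so $Y^{\ws}\subset\langle u\rangle$.

Choose $Y'$ maximal with $Y\subset Y'\subset V$ and $\delta(Y')\le\delta(Y)$. Then $Y'$ is weakly optimal. By Gao's finiteness theorem \cite[Theorem 1.4]{Gao20}, there are finitely many pairs, each consisting of a Shimura subdatum and a normal subgroup $N$ of its group, such that $Y'^{\ws}$ is the image of an $N(\mathbb R)^+$-orbit in one of these subdata. After passing to a dense subset, the pair is the same for all $u$, and its special subvariety contains $V$. Then $N$ is normal in the generic Mumford--Tate group of $V$. As the family is split, the images of the orbits in $\langle V\rangle$ are the components of the fibers of a projection $q$.

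We may assume that $Y'$ is a component of a fiber of $q|_V$ of the generic dimension. Then $\delta(V)=\delta(\overline{qV})+\delta(Y')$. The fibers of $\langle u\rangle\to\langle qu\rangle$ are equidimensional, and one of them contains $Y^{\ws}$. Hence
\[\dim\langle qu\rangle\le b-\dim Y^{\ws}\le b-\delta(Y').\]
We apply the induction hypothesis to $\overline{qV}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We may assume that $A_0$ is principally polarized. Choose $\gamma_1,\dots,\gamma_r\in A_0$ such that $\Gamma$ lies in the division hull of the group they generate. As in \cite{Pink}, we adjoin them as constant coordinates. Let $V_m$ be the $\Qb$-Zariski closure of $V^m\times\{(\gamma_1,\dots,\gamma_r)\}$ in $\mathfrak A_g^{m+r}$. Then
\[\dim V_m\le m\dim V+O(1),\qquad\dim V_m^{\ws}\ge m\dim V^{\ws}.\]

The tuples of points of $V\cap(\mathfrak A_g)_\Gamma^{[k]}$ give a $\Qb$-dense subset of $V_m$. Each of them lies in a fiber isogenous to $A_0^{m+r}$, and in an algebraic subgroup of dimension at most $m(g-k)+rg$. By \eqref{eq:ws}, it lies in a special subvariety of dimension at most $m(g-k)+rg+\dim A_g$. Lemma \ref{lem:split} and Proposition \ref{prop:complex} give
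\[m\delta(V)\le m(g-k)+O(1).\]
We let $m$ tend to infinity.\qed

\subsection{Proof of Theorem \ref{thm:scheme}}
Shrinking $S$, passing to a finite cover and applying an isogeny do not affect the statement. So we may assume that $\cA$ is a pull-back of $\mathfrak A_g$. Let $V$ be the closure of the image of $\mathcal V$. Then $\dim\pi V=\operatorname{var}(\cA)$. Theorem \ref{thm:main} and \eqref{eq:ws} give
\[\dim A(V)\le g-k+\dim\mathcal V-\operatorname{var}(\cA).\]
We take for $\mathcal W$ the closure of the pull-back of the translate of $A(V)$ that contains the generic point of $V$.\qed

\subsection{Proof of Corollary \ref{cor}}
By Lemma \ref{lem:split}, we may work in a split family in which $\pi V$ is Hodge generic. Then $V^{\ws}$ is a component of a fiber of a projection $(s,x)\mapsto(s_I,\epsilon x)$ on $\langle V\rangle$. Let $u_0=(s_0,x_0)$ be the image of $V$, so that $\dim\langle V\rangle=\dim V^{\ws}+\dim\langle u_0\rangle$. Let $\Gamma$ be the division hull of the group of images of $x_0$ under homomorphisms to $A_0$.

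If $u=(s,x)\in V$ and $\phi:A_0\to\cA_s$ is an isogeny, then $x\in\phi(\Gamma)+(B(x)\cap\ker\epsilon)$. By \eqref{eq:ws}, the last group has dimension
\[\dim B(x)-\dim B(x_0)\le\dim\langle u\rangle-\dim\langle u_0\rangle.\]
For the points in the corollary, this is less than $\delta(V)$. By Theorem \ref{thm:main}, they are not Zariski dense.\qed

\end{document}
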